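\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)},ref=\roman*}

\newcommand{\RR}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\mt}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PH}{PH}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\title[Deforming discretized Anosov flows]{Deforming discretized Anosov flows on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

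\begin{document}

\begin{abstract}
Let $f$ be a discretized Anosov flow with transitive center flow, on a closed $3$-manifold whose fundamental group is not virtually solvable. We prove that every large iterate of $f$ is joined to the time-one map of a smooth Anosov flow by a path of partially hyperbolic diffeomorphisms. Up to iterates, this classifies up to deformation the dynamically coherent partially hyperbolic diffeomorphisms of hyperbolic manifolds, and the partially hyperbolic diffeomorphisms of Seifert manifolds that are homotopic to the identity.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $3$-manifold. A $C^1$ diffeomorphism $f$ of $M$ is called \emph{partially hyperbolic} when $TM$ is a sum $E^s\oplus E^c\oplus E^u$ of invariant line bundles and there is $n\ge1$ for which
\[
\|Df^n|_{E^s}\|<\min\{1,\|Df^n|_{E^c}\|\},\qquad \|Df^n|_{E^u}\|>\max\{1,\|Df^n|_{E^c}\|\}
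\]
at every point. These diffeomorphisms form a $C^1$-open set $\PH(M)$. We write $f\simeq g$, and say that $f$ \emph{deforms} to $g$, if they lie in the same path component of $\PH(M)$.

The basic examples are the time-one maps of Anosov flows. A partially hyperbolic diffeomorphism is a \emph{discretized Anosov flow} if $f(x)=\Phi_{\tau(x)}(x)$, where $\Phi$ is a topological Anosov flow tangent to $E^c$ and $\tau>0$ is continuous. We call $\Phi$ the \emph{center flow}. In general it is not smooth.

Pujals proposed that partially hyperbolic diffeomorphisms in dimension $3$ should all come from Anosov flows or from algebraic examples \cite{BW}. Barthelm\'e, Fenley, Frankel and Potrie announced in \cite{BFFP0}, and proved in \cite{BFFP1,BFFP2}, that $f$ has an iterate which is a discretized Anosov flow in two situations: when $M$ is hyperbolic and $f$ is dynamically coherent, and when $M$ is Seifert fibered and $f$ is homotopic to the identity. The examples of \cite{BGHP} led to the larger class of collapsed Anosov flows \cite{BFP}. Fenley and Potrie \cite{FP2} showed that this class contains every chain transitive example when $\pi_1(M)$ has exponential growth, and every self orbit equivalence of an oriented Anosov flow is realized in it \cite[Appendix]{BM}.

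These theorems compare $f$ with a model through a continuous map. They do not say whether $f$ can be obtained by deforming the model, which is the strongest reading of Pujals' proposal. This article answers that question, up to iterates, for discretized Anosov flows.

\subsection{Conjugacy, integrability, and deformation}
Martinchich \cite{Ma} proved that discretized Anosov flows fill whole components of $\PH(M)$, and found two invariants of these components. The first is the center flow, up to orbit equivalences isotopic to the identity. (Orbit equivalences always preserve the direction of the flow here.) The second is whether or not $E^c$ is uniquely integrable. It is so for the time-one map of an Anosov flow. Adapting \cite{HHU}, Martinchich built a discretized Anosov flow on a torus bundle for which it is not. No iterate of that example deforms to a time-one map.

When the invariants agree, the natural way to deform $f$ is to push points further along the center. This runs into two difficulties. The center holonomy need not be Lipschitz, so a smooth flow approximating $E^c$ may distort cones by an amount that is large compared with the accuracy of the approximation. Also, $E^u$ dominates $E^c$ only pointwise, and the push mixes the rates at different points of a center leaf.

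\subsection{Results}

\begin{thmintro}[Deformation to a time-one map]\label{thmA}
Let $f$ be a discretized Anosov flow on a closed $3$-manifold $M$ whose fundamental group is not virtually solvable, and assume that the center flow is transitive. Then there is a $C^\infty$ Anosov flow $\varphi$ on $M$ such that $f^N\simeq\varphi^1$ for all sufficiently large $N$.
\end{thmintro}

The center flow is transitive if $f$ is transitive, and also if $M$ is hyperbolic or Seifert fibered. A transitive topological Anosov flow is orbit equivalent to a $C^\infty$ Anosov flow by Shannon's theorem \cite{Sh}. Theorem~\ref{thmA} is therefore a consequence of the next two statements.

\begin{thmintro}[Integrability is the only obstruction]\label{thmB}
Let $f$ be a discretized Anosov flow on a closed $3$-manifold $M$, and let $h\colon M\to M_0$ be an orbit equivalence from its center flow to a $C^\infty$ Anosov flow $\varphi$. If $E^c$ is uniquely integrable, then there is a $C^\infty$ diffeomorphism $k\colon M\to M_0$, homotopic to $h$, such that $f^N\simeq k^{-1}\circ\varphi^1\circ k$ for all sufficiently large $N$.
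\end{thmintro}

The integrability hypothesis is necessary, by \cite{Ma}.

\begin{thmintro}[The obstruction vanishes]\label{thmC}
Let $f$ be a discretized Anosov flow on a closed $3$-manifold. If the center flow is transitive and is not orbit equivalent to a suspension, then $E^c$ is uniquely integrable.
\end{thmintro}

Combining these with \cite{BFFP1,BFFP2} and \cite{Ma} gives the following.

\begin{corintro}[Hyperbolic and Seifert manifolds]\label{corD}
Let $f\in\PH(M)$. Assume either that $M$ is hyperbolic and $f$ is dynamically coherent, or that $M$ is Seifert fibered and $f$ is homotopic to the identity. Then some iterate of $f$ deforms to the time-one map of a $C^\infty$ Anosov flow. In the Seifert case this flow can be taken to be a finite lift of the geodesic flow of a hyperbolic orbifold.
\end{corintro}

\begin{corintro}[A complete invariant]\label{corE}
Let $M$ be orientable and let $f_1,f_2\in\PH(M)$ satisfy the hypotheses of Theorem~\ref{thmA}. Then $f_1^N\simeq f_2^N$ for all large $N$ if and only if their center flows are orbit equivalent by a homeomorphism homotopic to the identity.
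\end{corintro}

The closest earlier deformation results concern pairs of smooth flows. Bowden and Massoni \cite{BM} join orbit equivalent oriented Anosov flows through projectively Anosov flows, and Gu and Shi \cite{GS} study the space of smooth Anosov flows in an orbit equivalence class. Our Lemma~\ref{l.smooth} is in the spirit of the smoothing theorem of \cite{BM}, but applies to a foliation that is not $C^1$. The idea of playing two oppositely oriented periodic orbits against each other, used for Theorem~\ref{thmC}, comes from the work of Fenley and Potrie on accessibility \cite{FP1}. They also obtain integrability properties of collapsed Anosov flows in \cite{FP2}, and Theorem~\ref{thmC} may overlap with those. We give a direct proof.

We do not know how to remove the iterate, and we do not treat collapsed Anosov flows with a nontrivial self orbit equivalence.

After an outline in \S\ref{s.outline}, we prove Theorem~\ref{thmC} in \S\ref{s.unique} and Theorem~\ref{thmB} in \S\ref{s.smooth}--\ref{s.path}. The corollaries are in \S\ref{s.cor}, and \S\ref{s.limits} discusses what remains open.

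\section{General outline}\label{s.outline}

From now on $f$ is a discretized Anosov flow, and $X^c$ is the unit vector field spanning $E^c$ in the direction of the center flow. We fix an orbit equivalence $h\colon M\to M_0$ from the center flow to a $C^\infty$ Anosov flow $\varphi$ with generator $X$. For Theorem~\ref{thmC} it is provided by \cite{Sh}.

We work in the universal covers and keep the same names for lifted objects. The lift of $f$ is the one that moves each point forward along its center leaf; it commutes with deck transformations. All constructions are equivariant, so compactness of $M$ gives uniform estimates. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Standard facts}
We use the following; see \cite{BFFP1,Ma} for discretized Anosov flows and \cite{Ba1,Fe1} for Anosov flows.

\begin{enumerate}[label=(F\arabic*),ref=F\arabic*]
\item\label{F1} The weak foliations $\cW^{cs},\cW^{cu}$ of the center flow have $C^1$ leaves tangent to $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Their leaves in $\mt$ are planes, each fixed by $f$. A transversal meets a leaf at most once, and leaves of the two foliations meet in at most one center leaf. The orbit space $\cO$ of $\varphi$ in $\widetilde M_0$ is a smooth plane, which $h$ identifies with the space of center leaves. The weak foliations of $\varphi$ are $C^1$ \cite{HP}.
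\item\label{F2} In $\mt$, an unstable leaf meets every center leaf of its $\cW^{cu}$-leaf exactly once, and likewise for stable leaves. Indeed, two center leaves in a leaf of $\cW^{cu}$ are backward asymptotic, which gives an intersection after applying $f^{-n}$. Uniqueness is the Poincar\'e--Bendixson theorem.
\item\label{F3} The local stable saturation of a $C^1$ arc tangent to $E^c$ is a $C^1$ surface tangent to $E^{cs}$ \cite{BI}. Hence local stable holonomy onto a plaque of $\cW^{cu}$ takes arcs directed by $X^c$ to arcs directed by $X^c$.
\item\label{F4} Let $\cC^u,\cC^s$ be continuous fields of closed cones, each around a line. Say that a linear isomorphism $T$ between tangent spaces is \emph{good} if $T$ sends the nonzero vectors of $\cC^u$ into the interior of $\cC^u$ and expands them by a factor greater than $2$, and $T^{-1}$ does the same for $\cC^s$. A diffeomorphism whose derivative is everywhere good is partially hyperbolic \cite{CP}.
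\end{enumerate}

\subsection{Strategy for Theorem~\ref{thmB}}
We approximate $\cW^{cs}$ and $\cW^{cu}$ by $C^1$ foliations that have the same holonomy as the weak foliations of $\varphi$ (\S\ref{s.smooth}). With suitable choices at the source and at the target, $f^N$ sends each approximate center curve at the source to the corresponding one at the target. Its graph is then a hypersurface in the $4$-manifold $\cP$ of pairs of points on corresponding curves. We deform $f^N$ by moving this hypersurface inside $\cP$.

To do so we build a function $\Theta$ on $\cP$, essentially the $\varphi$-time from the first point to the second (\S\ref{s.time}). Its derivative is close to a fixed form, chosen \emph{before} the foliations are approximated. This order of choices overcomes the first difficulty of the introduction. The level sets of $\Theta$ are graphs of maps with bounded center derivative, and they satisfy the cone conditions at all points lying ahead of the graph of $f^N$. We pass from that graph to a high level set through hypersurfaces that are, at each point, either very close to the graph or tangent to a level set (\S\ref{s.path}). Rates at different points are never compared, which overcomes the second difficulty.

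\section{Unique integrability}\label{s.unique}

This section proves Theorem~\ref{thmC}. After passing to a finite cover, which preserves the hypotheses, we assume that $E^s$ and $E^u$ are orientable. An \emph{integral arc} is a $C^1$ arc directed by $X^c$.

Let $L$ be a leaf of $\cW^{cu}$ in $\mt$. By \eqref{F2} there is a continuous function $t\colon L\to\RR$ whose level sets are the unstable leaves, which increases along center leaves, and which satisfies $t\circ f=t+1$. It is strictly increasing along every integral arc in $L$. Call an integral arc in $L$ \emph{flat} if $t$ increases by at most $1$ along it. This means that the arc does not pass the unstable leaf of the $f$-image of its initial point. So flatness does not depend on the choice of $t$, and it is preserved by $f$ and by deck transformations.

Suppose that $E^c$ is not uniquely integrable. Then some short integral arc is not contained in a center plaque. Replacing $f$ by $f^{-1}$ if necessary, it is not contained in a plaque of $\cW^{cs}$. Projecting it by \eqref{F3} and taking a subarc, we get a flat arc $\zeta$ in a leaf of $\cW^{cu}$ whose endpoints lie on different center leaves. These bound a segment $I$ in an unstable leaf of $\cO$. Orient $E^u$, and with it all unstable leaves of $\cO$, so that $\zeta$ starts over the initial point of $I$.

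\begin{lema}\label{l.flat}
Let $J$ be any compact segment in an unstable leaf of $\cO$. There is a flat arc lying over $J$ that starts over the initial point of $J$ and ends over its terminal point.
\end{lema}

\begin{proof}
Points with dense forward $\varphi$-orbit form a dense set saturated by weak stable leaves, so one of them lies over the interior of $I$. The flow expands the strong unstable segment through this point. Hence there are deck transformations $\gamma_n$ and segments $J_n\subset\gamma_nI$ that converge to $J$. The arc $\gamma_n\zeta$ has a subarc $\zeta_n$ that lies over $J_n$ and crosses it in the positive direction. Applying powers of $f$, we may assume that the initial points $m_n$ of the $\zeta_n$ converge.

The arc $\zeta_n$ lies in the rectangle over $J_n$ bounded by the unstable leaves of $m_n$ and $f(m_n)$. By \eqref{F2} and continuity of the foliations, these rectangles stay in a compact set. The lengths of the $\zeta_n$ are bounded. Otherwise some $\zeta_n$ would come back close to itself within its leaf of $\cW^{cu}$, and would meet an unstable leaf twice. A limit of the $\zeta_n$ is the required arc.
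\end{proof}

Since $\varphi$ is not orbit equivalent to a suspension, $\cO$ contains a periodic lozenge \cite{Ba1,Fe1,Fe2}. What we need from it is the following. There are orbits $o,o'\in\cO$, open unstable half-leaves $B,B'$ based at $o,o'$, and a deck transformation $\gamma$ preserving $B$ and $B'$, such that:
\begin{itemize}
\item $\gamma$ translates the orbit $o$ forward and the orbit $o'$ backward;
\item a stable leaf of $\cO$ meets $B$ if and only if it meets $B'$.
\end{itemize}

Let $L,L'$ be the leaves of $\cW^{cu}$ containing $o,o'$, with functions $t,t'$ as above. By \eqref{F2}, sliding along stable leaves defines a homeomorphism $\rho$ from the part of $L$ over $B$ to the part of $L'$ over $B'$. It commutes with $f$ and $\gamma$, and the induced map $B\to B'$ preserves orientation. Moreover $\rho$ and $\rho^{-1}$ take integral arcs to integral arcs: apply \eqref{F3} after using a large power of $f$ to shorten the stable segments.

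On the space of unstable leaves of $L$, the map $\gamma$ commutes with the translation $f$. So it has a translation number $\theta$, and $|t(\gamma^nm)-t(m)-n\theta|\le1$ for $m\in L$. Define $\theta'$ in the same way for $L'$. The arcs $[m,f(m)]$ of center leaves have bounded length, so $\theta>0>\theta'$.

Put $\Delta=t'\circ\rho-t$ and fix $a\in B$. As $\Delta$ is continuous and $f$-invariant, it is bounded on the center leaf $a$. Therefore
\[
\Delta=-n(\theta-\theta')+O(1)\quad\text{on the center leaf }\gamma^na .
\]
Take $n$ large and let $J\subset B$ be the segment bounded by $a$ and $\gamma^na$.

If $J$ is oriented from $a$ to $\gamma^na$, take the flat arc over $J$ given by Lemma~\ref{l.flat}. Along its image under $\rho$, the increment of $t'$ is at most $-n(\theta-\theta')+O(1)<0$. If $J$ is oriented from $\gamma^na$ to $a$, take the flat arc over the corresponding segment of $B'$. Along its image under $\rho^{-1}$, the increment of $t$ is at most $-n(\theta-\theta')+O(1)<0$. Both cases are impossible, because $t$ and $t'$ increase along integral arcs. This proves Theorem~\ref{thmC}. \qed

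\section{Smoothing the invariant foliations}\label{s.smooth}

Fix a smooth line field $U$ transverse to $E^{cs}$. Cover $M$ by finitely many smooth charts $(z,u)\in\RR^2\times\RR$ in which $U$ is spanned by $\partial_u$ and $u$ is arclength along $U$. In each chart let $x=x_0\circ h$, where $x_0$ is a $C^1$ submersion defining the weak stable foliation of $\varphi$. The plaques of $\cW^{cs}$ are the graphs $u=Z(z,x)$. The functions $Z$ and $\partial_zZ$ are continuous, and we may assume that $Z$ is strictly increasing in $x$.

Changes of the coordinate $z$ are smooth and do not involve $x$. Changes of the coordinate $x$ are $C^1$ and do not involve $z$. So the charts $(z,x)$ form a $C^1$ atlas on $M$, in general incompatible with the given one.

An \emph{$\eps$-smoothing} of $\cW^{cs}$ is a map $H\colon M\to M$ that moves points along $U$ and that takes, in each chart, the point with coordinates $(z,x)$ to the point with $(z,u)=(z,Z^H(z,x))$, where
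\[
Z^H\text{ is }C^1,\qquad \partial_xZ^H>0,\qquad |Z^H-Z|\le\eps,\qquad|\partial_zZ^H-\partial_zZ|\le\eps .
\]
For small $\eps$ such a map is a homeomorphism, being a local homeomorphism close to the identity. The functions $x\circ H^{-1}$ are $C^1$ submersions. Thus $H\cW^{cs}$ is a $C^1$ foliation, whose tangent planes tend uniformly to $E^{cs}$ as $\eps\to0$. Convex combinations of $\eps$-smoothings, taken along $U$, are $\eps$-smoothings. We define $\eps$-smoothings $K$ of $\cW^{cu}$ in the same way.

\begin{lema}\label{l.smooth}
For every $\eps>0$ there are $\eps$-smoothings of $\cW^{cs}$ and of $\cW^{cu}$.
\end{lema}

\begin{proof}
Take a partition of unity $\chi_i$ that is $C^1$ in the atlas $(z,x)$, and consider the measure $\sum\chi_i|dx_i|$ on the integral curves of $U$. In a chart it reads $e(z,x)|dx|$, where $e>0$ and $\partial_ze$ are continuous. Given $\delta>0$, let $x_\pm(z,x)$ be the points at distance $\delta$ on either side of $x$ for this measure. They are $C^1$ by the implicit function theorem, with $e(z,x_\pm)\partial_xx_\pm=e(z,x)$ and $\partial_zx_\pm=O(\delta)$. Set
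\[
Z^H(z,x)=\frac1{2\delta}\int_{x_-}^{x_+}Z(z,x')\,e(z,x')\,dx' .
\]
This does not depend on the chart, since changes of $u$ are affine along $U$. The function $Z^H$ is $C^1$, it tends to $Z$ as $\delta\to0$, and
\[
\partial_xZ^H=\frac{e(z,x)}{2\delta}\bigl(Z(z,x_+)-Z(z,x_-)\bigr)>0 .
\]
Finally $\partial_zZ^H$ is the average of $\partial_zZ$ over $[x_-,x_+]$, plus
\[
\frac1{2\delta}\Bigl(\int_{x_-}^{x_+}Z\,\partial_ze\,dx'+(Ze)(z,x_+)\,\partial_zx_+-(Ze)(z,x_-)\,\partial_zx_-\Bigr).
\]
This expression vanishes when $Z$ is replaced by a constant. It is therefore bounded by $C$ times the oscillation of $Z(z,\cdot)$ on $[x_-,x_+]$, and $\partial_zZ^H\to\partial_zZ$ uniformly.
\end{proof}

\begin{lema}\label{l.pull}
Let $H$ and $K$ be $\eps$-smoothings of $\cW^{cs}$ and $\cW^{cu}$, with $\eps$ small. For large $N$ there are $\eps$-smoothings $H_N$ and $K_N$ such that
\[
H_N(L)=f^{-N}H(L),\qquad K_N(L')=f^NK(L')
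\]
for all leaves $L$ of $\cW^{cs}$ and $L'$ of $\cW^{cu}$ in $\mt$. Each point of $H_N(L)$ is joined to $L$ by an unstable segment which, together with its image under $f^N$, has length $O(\eps)$.
\end{lema}

\begin{proof}
Sliding along unstable segments of length $O(\eps)$ gives a homeomorphism $H^u\colon L\to H(L)$. Since $f(L)=L$, the map $f^{-N}H^uf^N$ is a homeomorphism from $L$ to $f^{-N}H(L)$. It slides points along unstable segments whose lengths tend uniformly to $0$ as $N\to\infty$. By domination, the tangent planes of $f^{-N}H(L)$ tend uniformly to $E^{cs}$. So for large $N$ this surface is a graph over $L$ along $U$, and the graph function and its leafwise derivative tend to $0$. This defines $H_N$.

It remains to check regularity. Locally $x\circ H_N^{-1}$ is the composition of a $C^1$ submersion $x'\circ H^{-1}\circ f^N$ with a holonomy map of the weak stable foliation of $\varphi$. So it is a $C^1$ submersion with kernel transverse to $U$, which says that $Z^{H_N}$ is $C^1$ with $\partial_xZ^{H_N}\ne0$. The sign is positive because $H_N$ moves points a bounded distance along the lines tangent to $U$. The case of $K_N$ is symmetric.
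\end{proof}

Given $\eps$-smoothings $H$ and $K$, with $\eps$ small, define
\[
\pi_{H,K}\colon\mt\to\cO
\]
by sending $p$ to the center leaf along which the plaques $\cW^{cs}(H^{-1}p)$ and $\cW^{cu}(K^{-1}p)$ meet. This is an equivariant $C^1$ submersion. Its fiber over a center leaf $c$ is the intersection of a leaf of $H\cW^{cs}$ with a leaf of $K\cW^{cu}$. The fiber lies within $O(\eps)$ of $c$, and near each point of $c$ it is a single arc, almost tangent to $E^c$. Hence it is a line that follows $c$, and we orient it like $c$.

\section{A time function}\label{s.time}

From here until the end of \S\ref{s.path} we assume that $E^c$ is uniquely integrable. This is used only through the next lemma, an instance of Sullivan's duality argument \cite{Su}.

\begin{lema}\label{l.pos}
Let $A_0$ be a continuous $1$-form on $M$ whose integral is positive on all sufficiently long center arcs, and tends to infinity uniformly with their length. Then $(A_0+d\psi)(X^c)>0$ for some $\psi\in C^\infty(M)$.
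\end{lema}

\begin{proof}
Otherwise the affine space $\{(A_0+d\psi)(X^c)\}$ misses the open cone of positive continuous functions. By the Hahn--Banach theorem there is a probability measure $\mu$ with $\int A_0(X^c)\,d\mu\le0$ and $\int d\psi(X^c)\,d\mu=0$ for all $\psi$. Thus $\mu$ is a stationary solution of the continuity equation of $X^c$.

Embed $M$ in a Euclidean space and extend $X^c$ to a bounded continuous field. By the superposition principle \cite[Theorem 8.2.1]{AGS}, for any $R>0$ there is a random integral curve defined on $[0,R]$ whose position at each time has law $\mu$. Almost surely this curve lies in $M$, so by unique integrability it is a center arc of length $R$. The expected integral of $A_0$ along it is $R\int A_0(X^c)\,d\mu\le0$. For large $R$ this is a contradiction.
\end{proof}

\subsection{Three positive forms}
Let $\alpha$ be the continuous $\varphi$-invariant $1$-form on $M_0$ that equals $1$ on $X$ and vanishes on the strong bundles. Fix smooth line fields on $M_0$ transverse to the two weak foliations, and a smooth map $j\colon M\to M_0$ that is $C^0$-close to $h$.

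Suppose that $p\in\mt$ and that the orbit $o\in\cO$ passes close to $h(p)$. Let $j^s(p,o)$ and $j^u(p,o)$ be the projections of $j(p)$, along these line fields, to the local weak stable and weak unstable leaves of $o$. Let $j^c(p,o)$ be its nearest point projection to $o$. The three maps are $C^1$ in $(p,o)$.

For $*\in\{s,u,c\}$ define a continuous $1$-form on $M$ by
\[
A^*_0(v)=\alpha\bigl(\partial_pj^*(p,o_p)\,v\bigr),\qquad v\in T_p\mt,
\]
where $o_p$ is the orbit of $h(p)$. Along a center arc $o_p$ is constant. On a weak leaf in $\widetilde M_0$, the form $\alpha$ is the differential of a function that measures flow time and is constant on strong leaves. So the integral of $A_0^*$ on a center arc is the $\varphi$-time of its $h$-image, up to a bounded error. By Lemma~\ref{l.pos} we can fix smooth functions $\psi^*$ such that
\[
A^*=A_0^*+d\psi^*\quad\text{satisfies}\quad A^*(X^c)>0 .
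\]

\subsection{The function $\Theta$}
For $\xi\in T_o\cO$ and $R\in o$, let $|\xi|^u_R$ and $|\xi|^s_R$ be the norms of the strong unstable and strong stable components of a vector at $R$ that projects to $\xi$. There is $\kappa>0$ such that, for $\ell\ge0$,
\begin{equation}\label{e.hyp}
|\xi|^u_R\le Ce^{-\kappa\ell}|\xi|^u_{\varphi^\ell R},\qquad|\xi|^s_{\varphi^\ell R}\le Ce^{-\kappa\ell}|\xi|^s_R .
\end{equation}

Consider triples $(p,q,o)$ such that $o$ passes within a small distance $d$ of both $h(p)$ and $h(q)$. Put $P=j^s(p,o)$ and $Q=j^u(q,o)$. There are unique points $R_0,R_1\in o$ such that $P$ is on the strong stable leaf of $R_0$ and $Q$ is on the strong unstable leaf of $R_1$. The \emph{height} $\ell=\ell(p,q,o)$ is defined by $R_1=\varphi^\ell R_0$. We use the subscripts $p$ and $q$ for norms of $\xi$ taken at $R_0$ and $R_1$.

The height need not be differentiable, so we replace it by a $C^1$ function.

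\begin{prop}\label{p.theta}
On the triples of large height there is a $C^1$ function $\Theta$, invariant under deck transformations, such that $\Theta-\ell$ is bounded and
\begin{multline*}
\bigl|d\Theta(v,w,\xi)-A^u(w)+A^s(v)\bigr|\\
\le\omega(d)\bigl(|v|+|w|\bigr)+Ce^{-\kappa\ell/2}\bigl(|v|+|w|+|\xi|^u_q+|\xi|^s_p\bigr).
\end{multline*}
Here $\omega(d)\to0$ as $d\to0$.
\end{prop}

\begin{proof}
Near the diagonal of $M_0\times M_0$ set $D(m,m')=\langle\exp_m^{-1}m',X(m)\rangle/|X(m)|^2$. On the diagonal, $D=0$ and $\partial_2D(X)=1=-\partial_1D(X)$. The points $\varphi^{\ell/2}P$ and $\varphi^{-\ell/2}Q$ are at distance $O(e^{-\kappa\ell/2})$. So for large $\ell$ there is a unique $t$ near $\ell/2$ with
\[
D(\varphi^tP,\varphi^{-t}Q)=0 .
\]
It is a $C^1$ function of the triple, and the two points in this equation are at distance $O(e^{-\kappa\ell/2})$. Define
\[
\Theta=2t+\psi^u(q)-\psi^s(p).
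\]

Denote by a dot the derivative in the direction $(v,w,\xi)$. The point $P$ depends on $o$ only through its weak stable leaf. Hence $\dot P=\partial_pj^s(p,o)v+O(|\xi|^u_p)$, and by uniform continuity
\[
\alpha(\dot P)=A_0^s(v)+O(\omega(d)|v|)+O(|\xi|^u_p).
\]
In the same way $\alpha(\dot Q)=A_0^u(w)+O(\omega(d)|w|)+O(|\xi|^s_q)$. By \eqref{e.hyp}, the terms $|\xi|^u_p$ and $|\xi|^s_q$ are $O(e^{-\kappa\ell})(|\xi|^u_q+|\xi|^s_p)$.

The derivatives of $\varphi^tP$ and $\varphi^{-t}Q$ are
\[
(\alpha(\dot P)+\dot t)X+n\qquad\text{and}\qquad(\alpha(\dot Q)-\dot t)X+n',
\]
with $n,n'\in\ker\alpha$. The stable component of $n$ is $O(e^{-\kappa\ell/2}|\dot P|)$. Its unstable component measures the displacement of the weak stable leaf of $o$ at $\varphi^tP$. It is therefore $O(|\xi|^u_{\varphi^tR_0})=O(e^{-\kappa\ell/2}|\xi|^u_q)$. Symmetrically, $|n'|=O(e^{-\kappa\ell/2})(|\dot Q|+|\xi|^s_p)$. Differentiating $D=0$ gives
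\[
2\dot t=\alpha(\dot Q)-\alpha(\dot P)+O(e^{-\kappa\ell/2})\bigl(|\dot P|+|\dot Q|+|\xi|^u_q+|\xi|^s_p\bigr),
\]
and the proposition follows.
\end{proof}

We increase $\omega$ so that it also bounds the norm of $\alpha\circ\partial_pj^c(p,o)-A^c_0$ when $o$ passes within $d$ of $h(p)$.

\section{The deformation}\label{s.path}

\subsection{Choice of constants}
Writing $v=v^s+v^c+v^u$ in the splitting of $f$, let
\[
\cC^u=\{|v^c|\le\Lambda|v^u|,\ |v^s|\le|v^u|\},\qquad\cC^s=\{|v^c|\le\Lambda|v^s|,\ |v^u|\le|v^s|\}.
\]
Each cone is the union of two convex halves. Fix $\Lambda$ so large that the lines $\ker A^u\cap E^{cu}$ and $\ker A^s\cap E^{cs}$ are interior to $\cC^u$ and $\cC^s$ respectively. Then fix $\eta>0$ with $A^*(X^c)>4\eta$ for $*=s,u,c$, and so small that the following hold, together with their analogues with $s$ and $u$ exchanged.
\begin{enumerate}[label=(\alph*),ref=\alph*]
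\item\label{ca} A vector $w\neq0$ with $\dist(w,E^{cu})\le3\eta|w|$ and $|A^u(w)|\le3\eta|w|$ is interior to $\cC^u$.
\item\label{cb} A plane $F$ at angle at most $\eta$ from $E^{cs}$ separates the two halves of $\cC^u$, and $\dist(v,F)\ge\eta|v|$ for $v\in\cC^u$.
\end{enumerate}
Next fix $\eps>0$ so small that, for all $\eps$-smoothings $H$ and $K$:
\begin{itemize}
\item the smoothed foliations are at angle at most $\eta$ from $E^{cs}$ and $E^{cu}$;
\item the positive unit vectors $Y$ tangent to the fibers of $\pi_{H,K}$ satisfy $A^*(Y)>3\eta$;
\item the orbit $\pi_{H,K}(p)$ passes within $d$ of $h(p)$, where $\omega(d)\le\eta/2$.
\end{itemize}
Only now do we fix $\eps$-smoothings $H$ and $K$. Constants may depend on them from this point on.

A \emph{configuration} is a further pair $(H_-,K_+)$ of $\eps$-smoothings. It gives two foliations at the source and two at the target,
\[
\cA_-=H_-\cW^{cs},\quad\cB_-=K\cW^{cu},\qquad\cA_+=H\cW^{cs},\quad\cB_+=K_+\cW^{cu},
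\]
and submersions $\pi_-=\pi_{H_-,K}$ and $\pi_+=\pi_{H,K_+}$. Let $Y_\pm$ be the positive unit vectors tangent to their fibers. Set
\[
\cP=\{(p,q)\in\mt\times\mt:\pi_-(p)=\pi_+(q)\}.
\]
This is a $C^1$ manifold of dimension $4$. We regard $\ell$ and $\Theta$ as functions on it, taking $o=\pi_-(p)$. Up to a uniformly bounded error, $\ell$ is the $\varphi$-time from $h(p)$ to $h(q)$.

For $(v,w)\in T\cP$ put $\xi=D\pi_-v=D\pi_+w$. Since $\cA_+$ and $\cB_-$ do not depend on the configuration,
\begin{equation}\label{e.norms}
C^{-1}|\xi|^u_q\le\dist(w,T\cA_+)\le C|\xi|^u_q,\qquad C^{-1}|\xi|^s_p\le\dist(v,T\cB_-)\le C|\xi|^s_p
\end{equation}
with $C$ independent of it. By Proposition~\ref{p.theta} there is thus $\ell_1$, the same for all configurations, such that
\begin{equation}\label{e.dtheta}
|d\Theta(v,w)-A^u(w)+A^s(v)|\le\eta(|v|+|w|)\qquad\text{wherever }\ell\ge\ell_1 .
\end{equation}
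In particular, in this region,
\begin{equation}\label{e.mono}
2\eta\le d\Theta(0,Y_+)\le C,\qquad2\eta\le-d\Theta(Y_-,0)\le C .
\end{equation}

A covector on $\cP$ that is positive on $(0,Y_+)$ and negative on $(Y_-,0)$ has as kernel the graph of an isomorphism $T_p\mt\to T_q\mt$. We denote this isomorphism by $T_\Theta$ when the covector is $d\Theta$, and similarly for other functions. By \eqref{e.mono} and the implicit function theorem, for large $r$ the level set $\{\Theta=r\}$ is the graph of an equivariant $C^1$ diffeomorphism with derivative $T_\Theta$. It descends to $M$.

\begin{lema}\label{l.cone}
There is $\Gamma$, independent of the configuration, with the following property. Suppose that at a point of $\cP$ with $\ell\ge\ell_1$, all tangent vectors $(v,w)$ satisfy
\begin{equation}\label{e.gamma}
\dist(w,T\cA_+)\ge\Gamma\dist(v,T\cA_-),\qquad\dist(v,T\cB_-)\ge\Gamma\dist(w,T\cB_+).
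\end{equation}
Then $T_\Theta$ is good at this point.
\end{lema}

\begin{proof}
Let $v\in\cC^u$ be nonzero and $w=T_\Theta v$. By \eqref{cb} and \eqref{e.gamma},
\begin{equation}\label{e.exp}
|w|\ge\dist(w,T\cA_+)\ge\Gamma\eta|v|,
\end{equation}
and $\dist(w,T\cB_+)\le|v|/\Gamma$. For large $\Gamma$ this gives $|w|>2|v|$ and $\dist(w,E^{cu})\le3\eta|w|$. Since $d\Theta(v,w)=0$, inequality \eqref{e.dtheta} gives
\[
|A^u(w)|\le|A^s(v)|+\eta(|v|+|w|)\le3\eta|w| .
\]
So $w$ is interior to $\cC^u$ by \eqref{ca}. The argument for $T_\Theta^{-1}$ is symmetric.
\end{proof}

\subsection{From $f^N$ to a level set}
Let $g=f^N$ and take the configuration $(H_N,K_N)$ of Lemma~\ref{l.pull}. Then $g\cA_-=\cA_+$, $g\cB_-=\cB_+$ and $\pi_+\circ g=\pi_-$. So the graph of $g$ is contained in $\cP$.

By Lemma~\ref{l.pull}, any point $p$ is joined to a point $m$ of the center leaf $\pi_-(p)$ by an unstable segment followed by a stable segment, both of length $O(\eps)$ before and after applying $g$. So $p$ is $O(\eps)$-close to $m$, and $g(p)$ is $O(\eps)$-close to $g(m)$. It follows that $g$ preserves the orientation of the fibers. It also follows that $\ell(p,g(p))\ge C^{-1}N-C$, because $f$ advances $\varphi$-time by an amount bounded below.

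Let $\cP^+$ be the set of $(p,q)\in\cP$ such that $q$ equals $g(p)$ or lies ahead of it on its fiber. Equivalently, $g^{-1}(q)$ equals $p$ or lies ahead of it.

\begin{lema}\label{l.ahead}
If $N$ is large, then $Dg$ is good, and at every point of $\cP^+$ we have $\ell\ge\ell_1$ and \eqref{e.gamma}.
\end{lema}

\begin{proof}
The claim on $Dg$ follows from partial hyperbolicity, and the claim on $\ell$ from the estimate just made. Let $(v,w)$ be tangent to $\cP$ at $(p,q)\in\cP^+$. The planes $T\cA_\pm$ are uniformly transverse to $E^u$, and $Dg$ sends one to the other. So for some $\lambda<1$ depending only on $f$,
\[
\dist(Dg\,v,T\cA_+)\ge C^{-1}\lambda^{-N}\dist(v,T\cA_-).
\]
The vectors $Dg\,v$ and $w$ have the same image under $D\pi_+$, and $q$ is not behind $g(p)$. By \eqref{e.hyp} and \eqref{e.norms},
\[
\dist(w,T\cA_+)\ge C^{-1}\dist(Dg\,v,T\cA_+).
\]
The constants do not depend on $N$, so the first inequality of \eqref{e.gamma} holds for large $N$. For the second, compare $v$ with $Dg^{-1}w$, which is based at a point not behind $p$. The same reasoning gives
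\[
\dist(w,T\cB_+)\le C\lambda^N\dist(Dg^{-1}w,T\cB_-)\le C\lambda^N\dist(v,T\cB_-).\qedhere
\]
\end{proof}

Fix any $N$ for which Lemma~\ref{l.ahead} holds.

\begin{prop}\label{p.barrier}
For large $r$, the map $f^N$ deforms to the diffeomorphism with graph $\{\Theta=r\}$.
\end{prop}

\begin{proof}
Take a smooth vector field $V$ on $M$ with $\langle V,Y_+\rangle>0$. Near the graph of $g$ in $\cP^+$ set
\[
\sigma(p,q)=\langle\exp_{g(p)}^{-1}q,V(g(p))\rangle .
\]
On the graph we have $\sigma=0$, $d\sigma(0,Y_+)>0>d\sigma(Y_-,0)$ and $T_\sigma=Dg$. So there is a collar $\{0\le\sigma\le\delta\}$ of the graph on which these two inequalities hold and $T_\sigma$ is good.

Let $\beta\colon(0,\infty)\to[0,\infty)$ be smooth and nonincreasing, equal to $-\log\sigma$ near $0$ and to $0$ for $\sigma\ge\delta/2$. On $\cP^+$ minus the graph of $g$, define
\[
\Psi=\Theta-\beta(\sigma)\ \text{ in the collar},\qquad\Psi=\Theta\ \text{ outside it}.
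\]
In the collar $d\Psi=d\Theta+|\beta'(\sigma)|\,d\sigma$. Hence $d\Psi(0,Y_+)>0>d\Psi(Y_-,0)$ everywhere. For fixed $p$, the function $\Psi$ increases from $-\infty$ to $+\infty$ as $q$ moves forward from $g(p)$. For fixed $q$, it does the same as $p$ moves backward from $g^{-1}(q)$. So for every $r\in\RR$ the set $\{\Psi=r\}$ is the graph of a $C^1$ diffeomorphism $G_r$ of $M$, which depends continuously on $r$ in the $C^1$ topology.

We check that $DG_r=T_\Psi$ is good. Outside the collar this follows from Lemmas~\ref{l.cone} and~\ref{l.ahead}. Inside it, let $v\in\cC^u$ be nonzero. The vectors $T_\Theta v$, $T_\sigma v$ and $T_\Psi v$ differ by multiples of $Y_+$. Since $d\Psi$ is a positive combination of $d\Theta$ and $d\sigma$, the third lies on the segment joining the first two. These two are interior to $\cC^u$. They lie on the same side of $T\cA_+$, which contains $Y_+$, so by \eqref{cb} they lie in the same convex half of $\cC^u$. Therefore $T_\Psi v$ is interior to $\cC^u$. Its distance to $T\cA_+$ equals that of $T_\Theta v$, so $|T_\Psi v|>2|v|$ by \eqref{e.exp}. The argument for the inverse is symmetric. By \eqref{F4}, every $G_r$ is partially hyperbolic.

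The collar is compact modulo deck transformations, so $\Theta$ and $d\Theta$ are bounded on it. As $r\to-\infty$ we therefore have $\sigma\to0$ and $|\beta'(\sigma)|\to\infty$ uniformly on $\{\Psi=r\}$. It follows that $G_r\to g$ in the $C^1$ topology. For large positive $r$ we have $\{\Psi=r\}=\{\Theta=r\}$.
\end{proof}

\subsection{Making the foliations invariant}
For $a\in[0,1]$ consider the configuration
\[
\bigl((1-a)H_N+aH,\ (1-a)K_N+aK\bigr).
\]
Its submersions $\pi_\pm$ vary continuously with $a$ in the $C^1$ topology. By compactness of this family there is $C_N$ such that $\dist(v,T\cA_-)\le C_N|\xi|^u_p$ and $\dist(w,T\cB_+)\le C_N|\xi|^s_q$ for all $a$. Together with \eqref{e.hyp} and \eqref{e.norms}, this shows that \eqref{e.gamma} holds whenever $\ell$ is large enough, uniformly in $a$.

For large $r$, the diffeomorphisms with graph $\{\Theta=r\}$ therefore form a path in $\PH(M)$ as $a$ goes from $0$ to $1$, by Lemma~\ref{l.cone}. Let $F_r$ be its endpoint. With Proposition~\ref{p.barrier} we get $f^N\simeq F_r$ for all large $r$.

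At $a=1$ both $\pi_-$ and $\pi_+$ equal $\pi:=\pi_{H,K}$, so $F_r$ preserves every fiber of $\pi$. By \eqref{e.mono}, its derivative along the fibers is bounded above and below by positive constants independent of $r$.

\subsection{Reaching the time-one map}
Define
\[
k(p)=\varphi^{\psi^c(p)}\bigl(j^c(p,\pi(p))\bigr).
\]
This is an equivariant $C^1$ map at bounded distance from $h$, and it sends the fiber $\pi^{-1}(o)$ into $o$. Along the fiber, $\alpha(Dk\,Y)\ge A^c(Y)-\eta/2>0$. So $k$ maps each fiber diffeomorphically onto the corresponding orbit. As $\pi$ is a submersion, $k$ descends to a $C^1$ diffeomorphism $M\to M_0$, homotopic to $h$. It does not depend on $N$ or $r$.

We can write $kF_rk^{-1}(m)=\varphi^{\tau_r(m)}(m)$, where $\tau_r$ is a $C^1$ function on $M_0$ and
\[
|\tau_r-r|\le C,\qquad C^{-1}\le1+d\tau_r(X)\le C ,
\]
with $C$ independent of $r$. The same bounds hold for $\tau=(1-a)\tau_r+ar$ when $0\le a\le1$. So each map $m\mapsto\varphi^{\tau(m)}(m)$ is a diffeomorphism.

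The derivative of this map preserves the flow direction and the two weak bundles of $\varphi$. On the flow direction its norm lies in $[C^{-1},C]$. On the quotient of the weak unstable bundle by the flow direction its norm is at least $C^{-1}e^{\kappa r}$, and on the corresponding stable quotient it is at most $Ce^{-\kappa r}$. For large $r$ each weak bundle thus carries a triangular cocycle with dominated diagonal, and so contains an invariant line field with the rate of the quotient. Hence all these maps are partially hyperbolic, and
\[
kF_rk^{-1}\simeq\varphi^r\simeq\varphi^1 .
\]
We conclude that $f^N\simeq k^{-1}\varphi^1k$. Finally, $k$ is joined by a path of $C^1$ diffeomorphisms to a $C^\infty$ one, and conjugation preserves partial hyperbolicity. This proves Theorem~\ref{thmB}. \qed

\section{Hyperbolic and Seifert manifolds}\label{s.cor}

\begin{proof}[Proof of Theorem~\ref{thmA}]
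A suspension lives on a torus bundle, whose fundamental group is solvable. So Theorem~\ref{thmC} shows that $E^c$ is uniquely integrable. Shannon's theorem \cite{Sh} provides $h$ and $\varphi$. Apply Theorem~\ref{thmB} and pull the flow back to $M$ by $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
In both cases some iterate of $f$ is a discretized Anosov flow \cite{BFFP1,BFFP2}. If $M$ is hyperbolic, its center flow is transitive because $M$ is atoroidal \cite{Br1,Mo}. If $M$ is Seifert fibered, the center flow is orbit equivalent to a finite lift of the geodesic flow of a hyperbolic orbifold \cite{Gh,Ba2,Br2}. It is then transitive, and we can use that lift as $\varphi$. In neither case is the flow a suspension, so Theorems~\ref{thmC} and~\ref{thmB} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corE}]
The condition is necessary by \cite{Ma}. If it holds, we can apply Theorem~\ref{thmB} to $f_1$ and $f_2$ with the same flow $\varphi$ and with homotopic maps $h_1,h_2$. The resulting diffeomorphisms $k_1,k_2$ are homotopic. Since $M$ is closed, orientable and aspherical, they are isotopic \cite{Wa,BO,GMT}. Thus $k_1^{-1}\varphi^1k_1\simeq k_2^{-1}\varphi^1k_2$.
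\end{proof}

\section{Extensions and limits of the argument}\label{s.limits}

\subsection{Iterates}
The iterate is used in Lemma~\ref{l.ahead}, where $\lambda^{-N}$ has to absorb the distortion of the smoothed foliations and the height has to exceed $\ell_1$. We do not know whether $f$ itself deforms to a time-one map under the hypotheses of Theorem~\ref{thmA}.

\subsection{Non-transitive flows}
Theorem~\ref{thmB} applies to non-transitive center flows that have a smooth model. Theorem~\ref{thmC} uses transitivity in Lemma~\ref{l.flat}, to carry a flat arc to both sides of a lozenge. We do not know whether its conclusion holds without this assumption.

\subsection{Other self orbit equivalences}
The function $\Theta$ exists because $p$ and $f^N(p)$ follow the same orbit of $\varphi$. This fails for collapsed Anosov flows with a nontrivial self orbit equivalence, in particular for the double translations of \cite{BM}. Center arcs may then grow exponentially, in which case no representative has bounded center derivative under iteration. Classifying those up to deformation requires a different family of hypersurfaces.

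\end{document}
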